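\documentclass[12pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,hyperref}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{construction}[defi]{Construction}
\newtheorem*{notations}{Notation}
\theoremstyle{plain}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{pro}[defi]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\CN}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Bx}{\mathcal{B}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\Cyl}{\mathcal{Z}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\hau}{\mathcal{H}}
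\newcommand{\e}{\mathsf{e}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\bv}{\operatorname{BV}}
\newcommand{\sbv}{\operatorname{SBV}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\loc}{\mathrm{loc}}

\title[SBV functions and De Giorgi's theorem in CC spaces]{SBV functions and De Giorgi's theorem in Carnot-Carath\'eodory spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that sets of finite perimeter have intrinsically rectifiable boundary in every Carnot-Carath\'eodory space, and in particular in Carnot groups of any step. We deduce that the closure of the piecewise smooth functions in BV$_X$ consists exactly of the functions whose singular derivative is carried by the approximate discontinuity set. The vector fields are only assumed to be smooth and to satisfy H\"ormander's condition.
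\end{abstract}

\maketitle

\section{Introduction}

A function of bounded variation is called \emph{special} when the singular part of its derivative is carried by its discontinuities. In Euclidean space, De Giorgi's structure theorem \cite{dg} implies that almost all these discontinuities are jumps across hypersurfaces, and G.~De Philippis, N.~Fusco and A.~Pratelli \cite{dpfp} proved that special functions are limits of piecewise smooth ones in the BV norm. The purpose of this paper is to establish both facts in arbitrary Carnot-Carath\'eodory (CC) spaces. Our starting point is the following result of M.~Di Marco, S.~Don and D.~Vittone; the terminology is recalled in Section~\ref{sec_prel}.

\begin{teo}[{\cite[Theorem 1.4]{ddv}}]\label{teo_ddv}
Let $\Omega$ be open in an equiregular CC space $(\R^n,X)$ and let $u\in\bv_X(\Omega)$. Suppose that
\begin{enumerate}
\item[(a)] $D^s_Xu$ is concentrated on the jump set $\J_u$;
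\item[(b)] $\J_u$ is countably $X$-rectifiable.
\end{enumerate}
Then $u$ is the limit in $\bv_X(\Omega)$ of functions $u_k\in C^\infty(\Omega\setminus\J_{u_k})$ such that $\J_{u_k}$ is a compact subset of $\J_u$ and lies in a $C^1_X$-hypersurface.
\end{teo}

Di Marco \cite{dm} has since shown that (b) always holds in equiregular spaces. Assumption (a) is more serious. A jump point is one where the blow-up of $u$ exists and is constant on two complementary half-spaces, and it was not known whether most discontinuities are of this kind. For the characteristic function of a set of finite perimeter, (a) is precisely the assertion of De Giorgi's blow-up theorem. The hypothesis one would like to have instead is the following, which says nothing about the shape of the discontinuities.

\begin{defi}\label{def_sbv}
Let $\Omega$ be open in a CC space and let $u\in\bv_X(\Omega)$. We write $u\in\sbv_X(\Omega)$ if $D^s_Xu$ is concentrated on the set $\Su_u$ of points where $u$ has no approximate limit. We call $u$ \emph{piecewise smooth} if $\J_u$ is a compact subset of a $C^1_X$-hypersurface contained in $\Omega$ and $u\in C^\infty(\Omega\setminus\J_u)$.
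\end{defi}

This definition of $\sbv_X$ is in the spirit of the one used in metric spaces \cite{amp}, and it includes the characteristic functions of bounded sets of finite perimeter. Comparing it with (a) leads to the rectifiability problem for such sets, called \emph{property $\mathcal R$} in \cite{dv}. B.~Franchi, R.~Serapioni and F.~Serra Cassano solved that problem in Heisenberg groups \cite{fssc01} and in Carnot groups of step two \cite{fssc03}; see \cite{marchi,ldm,agm} for extensions. In all these cases one shows that a set with constant horizontal normal is a half-space, which is false already in the Engel group \cite{fssc03,bld}. In a general Carnot group, L.~Ambrosio, B.~Kleiner and E.~Le Donne \cite{akl} proved that at almost every boundary point \emph{some} blow-up is a half-space. Don, Le Donne, Moisala and Vittone \cite{dlmv} covered the reduced boundary by sets with a cone property, and by intrinsic Lipschitz graphs in some groups. As far as we know, the problem has remained open beyond these results. We solve it in full generality.

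\begin{teo}\label{teo_structure}
Let $\Omega$ be an open subset of any CC space $(\R^n,X)$.
\begin{enumerate}
\item[(i)] Let $E$ have locally finite $X$-perimeter in $\Omega$. Then $|D_X\chi_E|$-almost every $p$ is a jump point of $\chi_E$ with triple $(1,0,\nu_E(p))$, and $|D_X\chi_E|$ is concentrated on countably many $C^1_X$-hypersurfaces.
\item[(ii)] If $u,v\in\bv_X(\Omega)$, then $|D_Xu|(\Su_v\setminus\J_u)=0$. Moreover, $|D_Xu|\res\Su_u$ is concentrated on countably many $C^1_X$-hypersurfaces.
\item[(iii)] Every equiregular CC space, and in particular every Carnot group, has property $\mathcal R$. In such a space $\hau^{Q-1}(\Su_u\setminus\J_u)=0$ for all $u\in\bv_X(\Omega)$, and $u\in\sbv_X(\Omega)$ if and only if $D^s_Xu$ is concentrated on a set of $\sigma$-finite $\hau^{Q-1}$-measure.
\end{enumerate}
\end{teo}

In particular, Definition~\ref{def_sbv} agrees with the definition in \cite{ddv} wherever the latter applies. Our approximation theorem covers every $\bv_X$ function and gives the exact size of the error.

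\begin{teo}\label{teo_approx}
Let $\Omega$ be an open subset of any CC space $(\R^n,X)$ and let $u\in\bv_X(\Omega)$. There are piecewise smooth functions $u_k$ with $\J_{u_k}\subseteq\J_u$ such that
\[
\|u-u_k\|_{L^1(\Omega)}\to0,\qquad |D_X(u-u_k)|(\Omega)\to 2\,|D^s_Xu|(\Omega\setminus\Su_u).
\]
Every sequence $(v_k)\subset\sbv_X(\Omega)$ converging to $u$ in $L^1(\Omega)$ satisfies
\[
\liminf_{k\to\infty}|D_X(u-v_k)|(\Omega)\ge 2\,|D^s_Xu|(\Omega\setminus\Su_u).
\]
In particular, the closure of the piecewise smooth functions in $\bv_X(\Omega)$ is exactly $\sbv_X(\Omega)$.
\end{teo}

Most of the work goes into Theorem~\ref{teo_structure}(i). After lifting the vector fields we work in a free Carnot group, and we use the automorphisms $\sigma_\ell$ that fix the normal direction and stretch the tangential ones by $\ell$. Let $\ell^q$ be their Jacobian. A failure of flatness at unit scale, observed in a box of height $1$ and large length $\ell$, looks like a boundary segment parallel to the normal. For sets with constant normal, such segments form a set of codimension greater than two (Theorem~\ref{teo_dim}). It follows that a box in which the normal is nearly constant contains at most $C\ell^{q-5/2}$ non-flat unit balls (Proposition~\ref{pro_cover}). A box in which the normal is not nearly constant carries a quadratic excess of at least $c\,\ell^{q-9/4}$, and the excess is summable over all scales at the price of a factor $\log\ell$. The gap between the two exponents shows that almost every point is non-flat at only finitely many dyadic scales.

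Several ingredients come from earlier work. Producing new invariant directions by the adjoint action is the idea of \cite{akl}, and the semigroup attached to the normal is that of \cite{bld,dlmv}. Theorem~\ref{teo_dim} follows Federer's dimension reduction \cite{fed70}. Summing a defect over scales and using boxes of large aspect ratio are features of \cite{ckn,ny} in the Heisenberg group, and the use of random partitions comes from \cite{ntv}. The passage from jump points to hypersurfaces adapts \cite{fssc01,delnin,dm}, and Section~\ref{sec_approx} refines the partition of unity argument of \cite{ddv}.

\section{Definitions and preliminary results}\label{sec_prel}

\begin{defi}
A \emph{CC space} is a pair $(\R^n,X)$, where $X=(X_1,\dots,X_m)$ are smooth vector fields whose iterated commutators span $\R^n$ at every point. For $\xi\in\R^m$ put $X_\xi=\sum\xi_iX_i$. The distance $d(p,p')$ is the infimum of the times needed to go from $p$ to $p'$ along a solution of $\dot\gamma=X_{c(t)}(\gamma)$ with $|c|\le1$. The space is \emph{equiregular} if the $X_i$ are linearly independent everywhere and, for each $k$, the commutators of length at most $k$ span a space of constant dimension. In that case $Q$ denotes its Hausdorff dimension.
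\end{defi}

\begin{notations}
Balls $B(p,r)$ and Hausdorff measures refer to $d$, and $\Omega$ is an open set. Adding a zero field if necessary, we assume $m\ge2$. Integrals and averages $\fint$ are taken with respect to Lebesgue measure unless another measure is shown. We recall from \cite{nsw} that, locally, $\leb^n$ is doubling for $d$ and $C^{-1}|p-p'|\le d(p,p')\le C|p-p'|^{1/s}$ for some $s\in\N$.
\end{notations}

\begin{defi}
A function $u\in L^1(\Omega)$ is in $\bv_X(\Omega)$ if there is a finite $\R^m$-valued measure $D_Xu$ with $\int\vp\,dD_{X_i}u=-\int u\operatorname{div}(\vp X_i)$ for all $\vp\in C_c^\infty(\Omega)$ and all $i$. The norm is $\|u\|_{L^1(\Omega)}+|D_Xu|(\Omega)$, and $D^s_Xu$ is the part of $D_Xu$ singular to $\leb^n$. A set $E$ has \emph{locally finite $X$-perimeter} if $\chi_E\in\bv_{X,\loc}(\Omega)$. We then write $D_X\chi_E=\nu_E|D_X\chi_E|$, and $\partial^*E$ is the set of points of $\Omega$ where the density of $E$ is neither $0$ nor $1$.
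\end{defi}

\begin{defi}
A continuous function $f$ is \emph{of class $C^1_X$} if its distributional gradient $Xf=(X_1f,\dots,X_mf)$ is continuous. A \emph{$C^1_X$-hypersurface} is a set which, near each of its points, is the zero set of such a function with $Xf\ne0$. In an equiregular space, a set is \emph{countably $X$-rectifiable} if countably many $C^1_X$-hypersurfaces cover $\hau^{Q-1}$-almost all of it. \emph{Property $\mathcal R$} means that $\partial^*E$ is countably $X$-rectifiable whenever $E$ has locally finite $X$-perimeter in an open set.
\end{defi}

\begin{defi}
Let $u\in L^1_\loc(\Omega)$. The set $\Su_u$ consists of the points $p$ for which no $z\in\R$ satisfies $\fint_{B(p,r)}|u-z|\to0$ as $r\to0$. We write $p\in\J_u$ if there are numbers $u^+\ne u^-$ and a smooth $f$, with $f(p)=0$ and $\nu_u:=Xf(p)$ of unit length, such that
\begin{equation}\label{eq_jump}
\lim_{r\to0}\fint_{B(p,r)}\big|u-u^+\chi_{\{f>0\}}-u^-\chi_{\{f<0\}}\big|=0.
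\end{equation}
We call $(u^+,u^-,\nu_u)$ the \emph{jump triple} at $p$.
\end{defi}

By the Lebesgue differentiation theorem, $\leb^n(\Su_u)=0$. In equiregular spaces these are the notions of \cite{dv}, where (i)--(iii) below are proved (see Section~2.3 and Theorems 1.2, 1.3 and 1.5 there). Statement (iv) is due to Ambrosio \cite{amb01}.

\begin{teo}\label{teo_known}
Let $(\R^n,X)$ be equiregular.
\begin{enumerate}
\item[(i)] For $u\in L^1_\loc(\Omega)$, the sets $\J_u\subseteq\Su_u$ are Borel. Condition \eqref{eq_jump} depends on $f$ only through $Xf(p)$. The jump triple is unique up to reversing the orientation and can be chosen Borel.
\item[(ii)] For $u\in\bv_X(\Omega)$, the set $\Su_u$ has $\sigma$-finite $\hau^{Q-1}$-measure. The measure $|D_Xu|$ vanishes on $\hau^{Q-1}$-null sets, and on Borel sets of $\sigma$-finite $\hau^{Q-1}$-measure that do not meet $\Su_u$.
\item[(iii)] If property $\mathcal R$ holds, then $\hau^{Q-1}(\Su_u\setminus\J_u)=0$ for every $u\in\bv_X(\Omega)$.
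\item[(iv)] If $E$ has locally finite $X$-perimeter, then $|D_X\chi_E|$ and $\hau^{Q-1}\res\partial^*E$ are mutually absolutely continuous.
\end{enumerate}
\end{teo}

We now introduce the model group. Let $\G$ be the free Carnot group of rank $m$ and step $s\ge3$, with left-invariant generators $Y_1,\dots,Y_m$ and dilations $\delta_r$. We use exponential coordinates with respect to a basis $(Y_I)$ of iterated commutators, so that Lebesgue measure is bi-invariant. Let $\pi\colon\G\to\R^m$ be the projection on the first layer, $|x|$ the CC distance from $x$ to the identity $0$, and $\B_R=\{|x|<R\}$. When working with $\G$, we let $Q$ be its Hausdorff dimension.

We give the Lie algebra the Euclidean norm it inherits from $\bigoplus_{k\le s}(\R^m)^{\otimes k}$, and we set $\|\psi\|=\sup(|\psi|+|\nabla\psi|)$, where $\nabla$ is the corresponding left-invariant gradient. Every invertible linear map of $\R^m$ extends to an automorphism of $\G$. Orthogonal maps give \emph{rotations}, which preserve all the structures above.

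For a unit vector $\omega\in\R^m$ and $h,\ell>0$, let $\Delta^\omega_{h,\ell}$ be the automorphism that multiplies $Y_\omega$ by $h$ and $Y_\xi$ by $\ell$ for $\xi\perp\omega$. Put $\sigma^\omega_\ell=\Delta^\omega_{1,\ell}$. Its Jacobian is $\ell^q$ for an integer $q\ge3$. Comparing lengths of horizontal curves gives $|\Delta^\omega_{h,\ell}x|\le\max\{h,\ell\}|x|$ and
\begin{equation}\label{eq_boxes}
\sigma^{\omega'}_\ell\B_R\subseteq\sigma^\omega_\ell\B_{3R}\qquad\text{if }\ell\ge1\text{ and }|\omega-\omega'|\le1/\ell.
\end{equation}
For \eqref{eq_boxes}, note that $\sigma^\omega_\ell\B_R$ is the ball for the horizontal norm $c\mapsto((1-\ell^{-2})(c\cdot\omega)^2+\ell^{-2}|c|^2)^{1/2}$, and that this norm is at most $\sqrt5$ times the one for $\omega'$.

\begin{defi}
For $\eta\ge0$ and $R\in(0,\infty]$, let $\CN^\omega(\eta,R)$ be the class of measurable $u\colon\G\to[0,1]$ such that
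\[
\int u\,Y_\xi\psi\le\eta\|\psi\|
\]
for all $0\le\psi\in C^\infty_c(\B_R)$ and all unit vectors $\xi\in\{\omega\}\cup\omega^\perp$. The functions in $\CN^\omega:=\CN^\omega(0,\infty)$ are said to have \emph{constant normal} $\omega$. They satisfy $Y_\omega u\ge0$, and $Y_\xi u=0$ for $\xi\perp\omega$.
\end{defi}

A system $X$ on an open subset of $\R^{\dim\G}$ is \emph{free} if the commutators $X_I$ form a basis at every point. In this case we put $\Phi_p(x)=\exp(\sum x_IX_I)(p)$. We need the following classical results of Rothschild and Stein \cite[Theorems 4 and 5]{rs}, Nagel, Stein and Wainger \cite{nsw}, and S\'anchez-Calle \cite{sc}.

\begin{teo}\label{teo_rs}
\begin{enumerate}
\item[(i)] Each point of a CC space has a neighbourhood $U$ such that, for some $s\ge3$ and some Euclidean ball $V$, there is a free system of the form $\tilde X_i=X_i+\sum_la_{il}(p,t)\partial_{t_l}$ on $U\times V$.
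\item[(ii)] Locally uniformly in $(p,t)\in U\times V$, for small $r$ and all measurable $g\ge0$ on $U$,
\[
C^{-1}\fint_{B(p,r/C)}g\le\fint_{\tilde B((p,t),r)}g\le C\fint_{B(p,r)}g.
\]
\item[(iii)] Let $X$ be free. Locally uniformly in $p$, the map $\Phi_p$ is a chart near $0$, the distance $d(p,\Phi_p(x))$ is comparable to $|x|$, and $\rho\,(\Phi_p\circ\delta_\rho)^*X_i=Y_i+O(\rho)$ in every $C^k$ norm on compact sets as $\rho\to0$.
\end{enumerate}
\end{teo}

All our uses of free systems are local. In the chart $\Phi_p\circ\delta_\rho$ with $\rho$ small, a cutoff allows one to continue the fields by the $Y_i$ outside a compact set while keeping them free. We may therefore regard a free system as an equiregular CC space with bounded balls, and apply Theorem~\ref{teo_known} to it.

\begin{lem}\label{lem_lift}
In the setting of Theorem~\ref{teo_rs}(i), let $u\in L^1_\loc(U)$ and $\tilde u(p,t)=u(p)$. Then $\Su_{\tilde u}=\Su_u\times V$ and $\J_{\tilde u}=\J_u\times V$, with the same jump triples. If $u\in\bv_{X,\loc}(U)$, then $D_{\tilde X}\tilde u=D_Xu\otimes dt$. Moreover, Theorem~\ref{teo_known}(i) holds in every CC space.
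\end{lem}
\begin{proof}
The formula for $D_{\tilde X}\tilde u$ follows from Fubini's theorem, because $t$-derivatives of test functions integrate to zero. Theorem~\ref{teo_rs}(ii) gives $\Su_{\tilde u}=\Su_u\times V$. It also shows that, for $f$ independent of $t$, \eqref{eq_jump} holds for $u$ at $p$ if and only if it holds for $\tilde u$ at $\tilde p=(p,t)$.

It remains to see that the normal $\nu$ at a point $\tilde p\in\J_{\tilde u}$ equals $Xf(p)$ for some affine $f$ on $U$. If not, there is a unit $c\in\R^m$ with $X_c(p)=0$ and $c\cdot\nu>0$. The point $\tilde p_r=\exp(r\tilde X_c)(\tilde p)$ projects to $p$. For a fixed small $\tau$ and all small $r$, the ball $\tilde B(\tilde p_r,\tau r)$ lies in $\tilde B(\tilde p,2r)$ on the positive side of the jump. Hence the mean of $|\tilde u-u^+|$ on it tends to $0$. By Theorem~\ref{teo_rs}(ii), $p\notin\Su_u$, which contradicts $\tilde p\in\Su_{\tilde u}$. The last statement follows by restricting to a slice $U\times\{t\}$.
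\end{proof}

The next lemma says that a single chart identifies a free system with $\G$, up to small errors, on a range of scales that is a power of $r$.

\begin{lem}\label{lem_chart}
Let $X$ be free on $\Omega$ and let $K\subset\Omega$ be compact. There are $\gamma\in(0,1)$ and $C$ such that the following hold for $p\in K$ and small $r$, where $\Psi=\Phi_p\circ\delta_r$ and $\mathcal U=\B_{r^{-\gamma}}$.
\begin{enumerate}
\item[(i)] $B(p,r^{1-\gamma}/C)\subseteq\Psi(\mathcal U)$, and for $x,y\in\mathcal U$
\[
C^{-1}|x^{-1}y|-r^\gamma\le r^{-1}d(\Psi(x),\Psi(y))\le C|x^{-1}y|+r^\gamma.
\]
\item[(ii)] For $x,y\in\mathcal U$ we have $\Phi_{\Psi(x)}(\delta_ry)=\Psi(x\,\Theta_x(y))$, where $\|\Theta_x-\mathrm{id}\|_{C^1(\mathcal U)}\le r^\gamma$.
\item[(iii)] Let $E$ have locally finite $X$-perimeter. Put $u=\chi_E\circ\Psi$ and $\lambda=c_pr^{1-Q}(\Psi^{-1})_\#D_X\chi_E$, where $c_p=|\det d\Phi_p(0)|^{-1}$. Then
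\[
\Big|\int u\,Y_\xi\psi+\int\psi\,\xi\cdot d\lambda\Big|\le r^\gamma\|\psi\|\qquad\text{for }\psi\in C_c^\infty(\mathcal U),\ |\xi|=1.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Put $\rho=r^{1-\gamma}$ and $\Psi_\rho=\Phi_p\circ\delta_\rho$. The inclusion in (i) follows from Theorem~\ref{teo_rs}(iii). The point $F(x,y)=\Psi_\rho^{-1}(\Phi_{\Psi_\rho(x)}(\delta_\rho y))$ is the time-one flow, started at $x$, of the field
\[
\textstyle\sum_Iy_I\rho^{|I|}\Psi_\rho^*X_I=\sum_Iy_IY_I+O(\rho).
\]
Hence $F(x,y)=xy+O(\rho)$ in $C^1$ on compact sets.

Given $x,x'\in\B_1$, we can write $x'=F(x,y)$ with $|y|$ comparable to $d(\Psi_\rho(x),\Psi_\rho(x'))/\rho$, which is bounded. Then $|x^{-1}x'|=|y|+O(\rho^{1/s})$.

Finally, $\mathfrak j=c_p|\det d\Phi_p|\circ\delta_\rho$ is $1+O(\rho)$ in $C^1(\B_1)$. Since $\operatorname{div}Y_i=0$, a change of variables gives, for $\psi\in C_c^\infty(\B_1)$,
\begin{align*}
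c_p\rho^{1-Q}\int\psi\circ\Psi_\rho^{-1}\,dD_{X_i}\chi_E
&=-\int(\chi_E\circ\Psi_\rho)\operatorname{div}(\psi\,\mathfrak j\,\rho\Psi_\rho^*X_i)\\
&=-\int(\chi_E\circ\Psi_\rho)Y_i\psi+O(\rho)\|\psi\|.
\end{align*}
Thus the three estimates hold for $\Psi_\rho$ on $\B_1$ with errors $O(\rho^{1/s})$. Passing to $\Psi=\Psi_\rho\circ\delta_{r^\gamma}$ multiplies the errors by at most $r^{-(Q+s)\gamma}$, so it suffices to take $\gamma$ small.
\end{proof}

We also use the following facts on blow-ups, which hold in any step; see \cite{amb02} and \cite[Section 4]{agm}.

\begin{teo}\label{teo_agm}
Let $X$ be free and let $E$ have locally finite $X$-perimeter. For $|D_X\chi_E|$-almost every $p$ one has
\[
\limsup_{r\to0}r^{1-Q}|D_X\chi_E|(B(p,r))<\infty,
\]
and the family $\chi_E\circ\Phi_p\circ\delta_r$ is relatively compact in $L^1_\loc(\G)$ as $r\to0$. Each limit is a function $\chi_F\in\CN^{\nu_E(p)}$, and both $F$ and its complement have positive measure in every $\B_R$.
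\end{teo}

\section{Functions with constant or almost constant normal}\label{sec_cn}

In this section we work in $\G$. After a rotation we may take $\omega=(1,0,\dots,0)$, and we mostly omit it from the notation. Put $\e_t=\exp(tY_1)$ and $\W=\{\pi_1=0\}$. Each $x\in\G$ is uniquely written as $x=\Pi(x)\,\e_{\pi_1(x)}$ with $\Pi(x)\in\W$.

The Lie algebra of $\W$ is generated by the vectors $\operatorname{ad}_{Y_1}^iY_j$ with $i\ge0$ and $j\ge2$, and $\sigma_\ell$ multiplies each of them by $\ell$. Hence $\W$ is a Carnot group with dilations $\sigma_\ell$. We give it a CC distance $d_\W$, normalized so that $d_\W(0,\Pi(x))\le1$ on $\B_1$. The symbols $B_\W$ and $\hau^\alpha_\W$ refer to this distance, and we fix
\[
\alpha=q-\tfrac52>0.
\]

Let $\mathcal V=\{Y_1,\pm Y_2,\dots,\pm Y_m\}$. Let $\Gamma_k$ be the compact set of products of $k$ factors $\exp(tV)$ with $V\in\mathcal V$ and $0\le t\le k$, and put $\Gamma=\bigcup_k\operatorname{int}\Gamma_k$. By Krener's theorem \cite[Theorem 8.1]{as}, $\bigcup_k\Gamma_k$ has interior points, so $\Gamma\ne\emptyset$ by Baire's theorem. The open set $\Gamma$ is invariant under all $\Delta_{h,\ell}$. It satisfies $\pi_1(\Gamma)=(0,\infty)$ and $\e_t\Gamma\cup\Gamma\e_t\subseteq\Gamma$ for $t\ge0$. Each of its compact subsets lies in some $\Gamma_k$.

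\begin{lem}\label{lem_order}
\begin{enumerate}
\item[(i)] If $g\in\Gamma_k$ and $0\le\psi\in C_c^\infty(\G)$, then $\psi(\cdot\,g^{-1})-\psi=-\sum_{V\in\mathcal V}V\psi_V$, where the $\psi_V\ge0$ are smooth, are supported in $(\spt\psi)\Gamma_k$, and satisfy $\|\psi_V\|\le C_k\|\psi\|$.
\item[(ii)] Let $K,K'$ be compact sets with $K^{-1}K'\subset\Gamma$. There are $C,R$ such that
\[
\int u\vp'\ge\int u\vp-C\eta\|\vp\|\|\vp'\|
\]
for all $u\in\CN(\eta,R)$ and all smooth probability densities $\vp,\vp'$ supported in $K,K'$ respectively.
\end{enumerate}
\end{lem}
\begin{proof}
For one factor, $\psi(\cdot\exp(-tV))-\psi=-V\int_0^t\psi(\cdot\exp(-\tau V))\,d\tau$. Telescoping gives (i).

For (ii), put $\psi_g(y)=\vp(y)\vp'(yg)$. This function vanishes unless $g\in K^{-1}K'$, and $\|\psi_g\|\le C\|\vp\|\|\vp'\|$. By (i),
\[
\int u(y)\big(\psi_g(yg^{-1})-\psi_g(y)\big)\,dy\ge-C\eta\|\vp\|\|\vp'\|.
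\]
Integrate over $g\in K^{-1}K'$, using $\int\psi_g(y)\,dg=\vp(y)$ and $\int\psi_g(yg^{-1})\,dg=\vp'(y)$.
\end{proof}

\subsection{The singular set}
The exponent $3$ in the next lemma is the source of the gain described in the introduction. We write $\mu^-$ for the negative part of a measure $\mu$.

\begin{lem}\label{lem_cubic}
Let $u\in\CN$, let $V$ be a left-invariant field with $Vu=0$, and put $Z=[V,Y_1]$. Then $Zu$ is a Radon measure, and for each compact $K$ there is $C$ such that
\[
\big((Y_1+\rho Z)u\big)^-(K)\le C|\rho|^3\qquad\text{for all }\rho\in\R.
\]
\end{lem}
\begin{proof}
The function $u$ is invariant under right translation by $\exp(tV)$. Hence the distribution $\mu_t=(\operatorname{Ad}_{\exp(tV)}Y_1)u$ is a right translate of the nonnegative measure $Y_1u$, namely $\mu_t(A)=(Y_1u)(A\exp(tV))$. It is also a polynomial in $t$ of degree less than $s$. So its coefficients, among them $Zu$, are linear combinations of $\mu_0,\dots,\mu_{s-1}$.

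With $\mathfrak m=\mu_0+\dots+\mu_{s-1}$ we can write $d\mu_t=P_x(t)\,d\mathfrak m(x)$. For $\mathfrak m$-almost every $x$, the polynomial $P_x$ is nonnegative on $\R$, and its coefficients are bounded by a constant depending only on $s$. We claim that any such polynomial $P$ satisfies
\begin{equation}\label{eq_poly}
\int_0^1(P+\rho P')^-\,dt\le C|\rho|^3.
\end{equation}
We may assume $|\rho|\le1$. At a point $t\in[0,1]$ where $P+\rho P'<0$, Taylor's formula gives
\[
0\le P(t+2\rho)\le P(t)+2\rho P'(t)+C\rho^2\le-P(t)+C\rho^2.
\]
The integral in \eqref{eq_poly} is therefore at most $|\rho|\int_{\{P\le C\rho^2\}}|P'|$. This is at most $sC|\rho|^3$, because $P\ge0$ has at most $s$ intervals of monotonicity.

Since $\partial_t\mu_t=(\operatorname{Ad}_{\exp(tV)}Z)u$, the measure $\mu_t+\rho\,\partial_t\mu_t$ is the corresponding right translate of $(Y_1+\rho Z)u$. With $K'=K\exp([-1,0]V)$ we get, for $t\in[0,1]$,
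\[
\big((Y_1+\rho Z)u\big)^-(K)\le\int_{K'}(P_x(t)+\rho P_x'(t))^-\,d\mathfrak m(x).
\]
Integrate in $t$ and use \eqref{eq_poly}.
\end{proof}

\begin{defi}
For $u\in\CN$ and $T>0$, the \emph{singular set} $\Sigma_T(u)$ consists of the $w\in\W$ for which there is $t\in[-T,T]$ with
\[
u\ge\tfrac23\ \text{ a.e.\ on }w\,\e_t\Gamma,\qquad u\le\tfrac13\ \text{ a.e.\ on }w\,\e_{t+1}\Gamma^{-1}.
\]
\end{defi}

Since $\Gamma$ is open, the singular set is closed and upper semicontinuous: if $u_i\to u$ weakly$^*$ in $L^\infty$ and $\Sigma_T(u_i)\ni w_i\to w$, then $w\in\Sigma_T(u)$. Moreover, $\Sigma_T(u(w\,\sigma_\rho\,\cdot))=\sigma_{1/\rho}(w^{-1}\Sigma_T(u))$ for $w\in\W$.

\begin{teo}\label{teo_dim}
For every $u\in\CN$ and $T>0$ we have $\hau^\alpha_\W(\Sigma_T(u))=0$.
\end{teo}
\begin{proof}
Let $\mathfrak h_k=\operatorname{span}\{\operatorname{ad}_{Y_1}^iY_j:0\le i\le k,\ j\ge2\}$, and let $\CN_k$ be the class of $u\in\CN$ with $Vu=0$ for all $V\in\mathfrak h_k$. Thus $\CN_0=\CN$.

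A function in $\CN_s$ is invariant under $\W$, so it is a function $g$ of $\pi_1$ alone. If it had a singular point, then $g\ge2/3$ a.e.\ on $(t,\infty)$ and $g\le1/3$ a.e.\ on $(-\infty,t+1)$, which is absurd. It therefore suffices to prove the following: if some $u\in\CN_k$ has $\hau^\alpha_\W(\Sigma_T(u))>0$, then so does some $u'\in\CN_{k+1}$.

Let $V$ range over a basis of $\mathfrak h_k$, put $Z=[V,Y_1]$, and let $\tau\in\mathbb Z$. By Lemma~\ref{lem_cubic},
\[
\vartheta=\sum_{\rho\in2^{-\N}}\rho^{-11/4}\big((Y_1+\tau\rho Z)u\big)^-
\]
is a Radon measure. For $M\in\N$, so is the measure $\vartheta_M=\Pi_\#(\vartheta\res\{|\pi_1|\le M\})$ on $\W$. Let $\hau^\alpha_\infty$ denote Hausdorff content in $\W$. By the density theorems \cite[2.10.19]{fed}, there is $w\in\Sigma_T(u)$ such that $\vartheta_M(B_\W(w,\rho))=O(\rho^\alpha)$ as $\rho\to0$, for all $V,\tau,M$, and such that
\begin{equation}\label{eq_content}
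\hau^\alpha_\infty\big(\Sigma_T(u)\cap B_\W(w,\rho_i)\big)\ge c\rho_i^\alpha
\end{equation}
for some $c>0$ and some sequence $\rho_i\to0$ in $2^{-\N}$.

Along a subsequence, $u_i=u(w\,\sigma_{\rho_i}\cdot)$ converges weakly$^*$ to some $u'\in\CN_k$. By \eqref{eq_content} and upper semicontinuity, every open cover of $\Sigma_T(u')\cap\overline B_\W(0,1)$ covers a set of content at least $c$. Hence $\hau^\alpha_\W(\Sigma_T(u'))>0$.

Since $\sigma_\rho$ fixes $Y_1$ and multiplies $Z$ by $\rho$, for every compact $K$ we have
\[
\big((Y_1+\tau Z)u_i\big)^-(K)\le\rho_i^{11/4-q}\,\vartheta(w\,\sigma_{\rho_i}K)=O(\rho_i^{11/4-q+\alpha})=O(\rho_i^{1/4}).
\]
Thus $(Y_1+\tau Z)u'\ge0$ for all $\tau\in\mathbb Z$, which forces $Zu'=0$. This proves $u'\in\CN_{k+1}$.
\end{proof}

\subsection{A covering estimate}
Define $\theta\in(0,1)$ by $\theta^{Q+s}=2^{-1/16}$, and let $D=\Delta_{\theta,2}$. Fix $g_0\in\Gamma$ with $|g_0|\le(1-\theta)/4$. Fix also a smooth rotation-invariant probability density $\kappa$ whose support $K_0\subset\B_{1/2}$ is so small that
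\begin{equation}\label{eq_kappa}
K_0^{-1}g_0D(K_0)\subset\Gamma,\qquad D(K_0)^{-1}g_0K_0\subset\Gamma.
\end{equation}
We write $\langle u\rangle(a)=\int u(ay)\kappa(y)\,dy$.

\begin{defi}\label{def_critical}
A function $u\colon\G\to[0,1]$ has an \emph{$(N,\omega)$-inversion} if there are $a,b\in\B_N$ with
\[
\omega\cdot(\pi(b)-\pi(a))\ge3,\qquad\langle u\rangle(a)\ge\tfrac34,\qquad\langle u\rangle(b)\le\tfrac14.
\]
The inversion is \emph{strong} if $\frac34,\frac14$ can be replaced by $\frac45,\frac15$.

Given $N,\eta,R$ and $L\in\{1,2,4,\dots\}$, a point $x$ is \emph{$(L,\omega)$-critical} for $u$ if $u(x\,\cdot)$ has an $(N,\omega)$-inversion and
\[
u(x\,\sigma^\omega_\ell\,\cdot)\in\CN^\omega(\eta\ell^{-1/8},R)\qquad\text{for }\ell=1,2,4,\dots,L.
\]
\end{defi}

\begin{pro}\label{pro_cover}
For every $N\ge1$ there are $\eta>0$, $R\ge1$ and $C$ such that the following hold for all $u$, $\omega$ and $L$.
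\begin{enumerate}
\item[(i)] If $x$ is $(L,\omega)$-critical, there is $0\le\psi\in C_c^\infty(\B_R)$ with $\|\psi\|\le C$ and
\[
-\int u(x\,\sigma^\omega_Ly)\,Y_\omega\psi(y)\,dy\ge1.
\]
\item[(ii)] For every $x_0\in\G$, the $(L,\omega)$-critical points in $x_0\sigma^\omega_L\B_1$ can be covered by $CL^\alpha$ balls of radius $1$.
\end{enumerate}
\end{pro}
\begin{proof}
All definitions are equivariant under rotations, so we keep $\omega=(1,0,\dots,0)$. Decreasing $\eta$ or increasing $R$ only shrinks the set of critical points, and we do so when needed.

\emph{Step 1: the inversion persists.} Let $x$ be $L$-critical, let $a,b$ be as in Definition~\ref{def_critical}, and put $t=\pi_1(a)+1$ and $u_j=u(x\,\sigma_{2^j}\cdot)$. We show that for $2^j\le L$ there are smooth probability densities $\kappa_j^\pm$, supported in $\B_{N+1}$ and with $\|\kappa_j^\pm\|\le2^{j/16}\|\kappa\|$, such that
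\begin{equation}\label{eq_persist}
\begin{aligned}
&\spt\kappa_j^+\subset\{\pi_1\le t\},&&\textstyle\int u_j\kappa_j^+\ge\frac23,\\
&\spt\kappa_j^-\subset\{\pi_1\ge t+1\},&&\textstyle\int u_j\kappa_j^-\le\frac13.
\end{aligned}
\end{equation}
Put
\[
c_j=\sigma_{2^{-j}}\big(a\,g_0\,D(g_0)\cdots D^{j-1}(g_0)\big),\qquad F_j(y)=c_j\,\Delta_{\theta^j,1}(y),
\]
with $c_0=a$, and let $\kappa_j^+$ be the density of $(F_j)_\#(\kappa\,dy)$. We have
\[
|c_j|\le N+|g_0|\sum_{i<j}(\theta^i+2^{i-j})\le N+\tfrac12,\qquad|\pi_1(c_j)-\pi_1(a)|\le\tfrac14,
\]
which locates the support of $\kappa_j^+$ as claimed.

The Jacobian of $F_j$ is at least $\theta^{jQ}$, and composition with $F_j^{-1}$ multiplies $\|\cdot\|$ by at most $\theta^{-js}$. By the choice of $\theta$, this gives the bound on $\|\kappa_j^+\|$. It also shows that
\[
u_j\circ F_j\in\CN(\eta2^{-j/16},R-N-1).
\]
Now $(u_{j+1}\circ F_{j+1})(y)=(u_j\circ F_j)(g_0Dy)$. We apply Lemma~\ref{lem_order}(ii) to $u_j\circ F_j$, to $\kappa$, and to the image of $\kappa$ under $y\mapsto g_0Dy$; this is allowed by \eqref{eq_kappa}. We obtain
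\[
\int u_{j+1}\kappa_{j+1}^+\ge\int u_j\kappa_j^+-C\eta2^{-j/16},
\]
with $C$ independent of $j$. Since $\int u_0\kappa_0^+\ge3/4$, the first line of \eqref{eq_persist} follows for small $\eta$. For the second line, replace $a,g_0$ by $b,g_0^{-1}$ and use the second inclusion in \eqref{eq_kappa}.

\emph{Step 2: proof of (i).} Choose a large dilate $g_1$ of $g_0$ with $g_1\overline\B_{N+2}\cup\overline\B_{N+2}\,g_1\subset\Gamma$, and put $\vp^\pm=\kappa(\cdot\,g_1^{\mp1})$. Let $2^j=L$. Lemma~\ref{lem_order}(ii), applied to the pairs $(\kappa_j^+,\vp^+)$ and $(\vp^-,\kappa_j^-)$, gives
\[
\int u_j(\vp^+-\vp^-)\ge\tfrac13-C\eta.
\]
Since $\vp^+=\vp^-(\cdot\,g_1^{-2})$, Lemma~\ref{lem_order}(i) gives $\vp^+-\vp^-=-\sum_VV\psi_V$ with fixed functions $\psi_V\ge0$. The terms with $V\ne Y_1$ contribute $O(\eta)$ to the integral. Hence $\psi=4\psi_{Y_1}$ works for small $\eta$.

\emph{Step 3: proof of (ii).} For $w\in\W$ let
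\[
\Cyl(w,L)=\{x:d_\W(w,\Pi(x))\le L,\ |\pi_1(x)|\le1\}.
\]
We claim that, for suitable $\eta,R,L_0$ and all $L\ge L_0$, the $L$-critical points in $\Cyl(w,L)$ can be covered by finitely many cylinders $\Cyl(w_l,\ell_l)$ with
\[
\ell_l\in\{1,2,4,\dots,L/2\},\qquad\sum_l\ell_l^\alpha\le L^\alpha.
\]
Assume the claim. An $L$-critical point is $\ell_l$-critical, and each cylinder with $L<L_0$ is covered by a bounded number of unit balls. So, by induction on $L$, the $L$-critical points in $\Cyl(w,L)$ are covered by $CL^\alpha$ unit balls. Since $\sigma_L\B_1\subset\Cyl(0,L)$, statement (ii) follows by left translation.

Suppose the claim fails for functions $u^i$, with $w=0$, $\eta_i\to0$, $R_i\to\infty$ and $L_i\to\infty$. Let $A_i\subset\Cyl(0,1)$ be the image under $\sigma_{1/L_i}$ of the critical points in $\Cyl(0,L_i)$; these sets are nonempty. We may assume that $\bar u_i=u^i\circ\sigma_{L_i}$ converges weakly$^*$ to some $u$.

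Consider points $x_i\in A_i$ converging, along a subsequence, to some $x$. The functions $\bar u_i(x_i\,\cdot)\in\CN(\eta_iL_i^{-1/8},R_i)$ converge weakly$^*$ to $u(x\,\cdot)$, so $u\in\CN$. We show that
\begin{equation}\label{eq_limitsing}
\Pi(x)\in\Sigma_{N+2}(u).
\end{equation}
We may assume that the numbers $t_i$ from Step 1 converge to some $t$, with $|t|\le N+1$. Let $y\in\e_t\Gamma$, so that $\e_{-\tau}y\in\Gamma$ for all $\tau\le t$. As $\rho\to0$, the compact sets
\[
K=\sigma_\rho\big(\overline\B_{N+1}\cap\{\pi_1\le t+\rho\}\big)
\]
shrink into a compact segment of $\{\e_\tau:\tau\le t\}$. We can therefore fix $\rho\in2^{-\N}$ and a compact neighbourhood $K'$ of $y$ with $K^{-1}K'\subset\Gamma$.

For large $i$, let $\vp_i$ be the image under $\sigma_\rho$ of the density $\kappa_j^+$ from Step 1, where $2^j=\rho L_i$. Then
\[
\spt\vp_i\subset K,\qquad\|\vp_i\|\le C_\rho L_i^{1/16},\qquad\int\bar u_i(x_i\,\cdot)\,\vp_i\ge\tfrac23.
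\]
By Lemma~\ref{lem_order}(ii), every smooth probability density $\vp'$ supported in $K'$ satisfies
\[
\int\bar u_i(x_i\,\cdot)\,\vp'\ge\tfrac23-C\eta_iL_i^{-1/16}\|\vp'\|,
\]
with $C$ independent of $i$. In the limit we find that $u(x\,\cdot)\ge2/3$ a.e.\ near $y$, hence a.e.\ on $\e_t\Gamma$. The same argument with $\kappa_j^-$ gives $u(x\,\cdot)\le1/3$ a.e.\ on $\e_{t+1}\Gamma^{-1}$. As $|\pi_1(x)+t|\le N+2$, this proves \eqref{eq_limitsing}.

By Theorem~\ref{teo_dim}, the compact set $\Sigma_{N+2}(u)\cap\overline B_\W(0,1)$ is covered by finitely many open balls whose radii $\rho_l\le1/2$ are powers of $2$ with $\sum\rho_l^\alpha\le1$. By \eqref{eq_limitsing} and compactness, these balls cover $\Pi(A_i)$ for large $i$. Applying $\sigma_{L_i}$ yields the cover that was assumed not to exist.
\end{proof}

\section{Proof of Theorem~\ref{teo_structure}}\label{sec_structure}

\subsection{Counting the non-flat balls}
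In this subsection $X$ is free on $\Omega$ and $E$ has locally finite $X$-perimeter. Fix $N\ge1$ and compact sets $K\subset\operatorname{int}K'$, $K'\subset\Omega$, and put $\mu=|D_X\chi_E|\res K'$. For large $k$, let $\mathcal A_k^N$ be the set of $p\in K$ such that
\begin{itemize}
\item $\mu(B(p,t))\le Nt^{Q-1}$ for all $t>0$;
\item $\chi_E\circ\Phi_p\circ\delta_{2^{-k}}$ has a strong $(N,\omega)$-inversion for every unit vector $\omega$.
\end{itemize}
Functions on $\G$ are extended by zero outside the chart. Let $\Net_k$ be a maximal $2^{-k}$-separated subset of $\mathcal A_k^N$.

\begin{pro}\label{pro_packing}
We have $\sum_k2^{-k(Q-1)}\#\Net_k<\infty$.
\end{pro}

Let $\eta,R$ be given by Proposition~\ref{pro_cover} and $\gamma$ by Lemma~\ref{lem_chart}. We will choose a small $\beta\in(0,1)$, then a large integer $n_0$, and finally consider only large $k$. Until the end of Lemma~\ref{lem_tests}, the constants $C$ do not depend on $\beta$ or $n_0$. Put $r=2^{-k}$ and $n_j=n_0+2Qj$. Let $J=J(k)$ be the largest integer with $2^{n_{J+1}}\le r^{-\gamma/2}$; it grows linearly in $k$.

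\begin{construction}\label{con_part}
For each $i\ge0$ choose a maximal $2^{-i-2}$-separated set $\{p_1,p_2,\dots\}$ in $K'$, and a radius $\tau_i$ uniformly distributed in $(2^{-i-2},2^{-i-1})$. Partition $K'$ by the sets
\[
K'\cap B(p_l,\tau_i)\setminus\bigcup_{l'<l}B(p_{l'},\tau_i).
\]
A ball $B(p,t)\subset K'$ can meet two of these sets only if $|d(p,p_l)-\tau_i|\le t$ for some $l$. By the doubling property, this has probability at most $Ct2^i$. Let $\D_i$ be the common refinement of the partitions of indices $0,\dots,i$. The $\D_i$ are nested, and their cells have diameter at most $2^{-i}$. Summing a geometric series, $B(p,t)$ lies in a single cell of $\D_i$ with probability at least $1-Ct2^i$.

Call $p\in\Net_k$ \emph{padded} if $B(p,2^{n_j/2}r)$ lies in a single cell of $\D_{k-n_j}$ for all $0\le j\le J+1$. For large $n_0$, each $p\in\Net_k$ is padded with probability at least
\begin{equation}\label{eq_padded}
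1-C\sum_{j\ge0}2^{-n_j/2}\ge\tfrac12.
\end{equation}

Now fix the radii $\tau_i$. For each cell $P$ choose a unit vector $\omega_P$ with $D_X\chi_E(P)=|D_X\chi_E(P)|\,\omega_P$. Let $\omega_j$ be the function equal to $\omega_P$ on each $P\in\D_{k-n_j}$. The numbers
\[
T_i=\sum_{P\in\D_i}|D_X\chi_E(P)|
\]
are nondecreasing in $i$ and at most $\mu(K')$.
\end{construction}

Fix a cell $P^*\in\D_{k-n_{J+1}}$ containing a padded point $p^*$. Let $\Psi,u,\lambda$ be as in Lemma~\ref{lem_chart}, with centre $p^*$. We identify $P^*$ and its subsets with their preimages under $\Psi$, which lie in $\B_{Cr^{-\gamma/2}}$. Let $\Net\subset\G$ be the set of padded points in $P^*$. For large $n_0$ and $k$, Lemma~\ref{lem_chart}(i),(ii) gives the following, for $x\in\Net$ and $j\le J+1$.
\begin{enumerate}
\item[(a)] The set $\Net$ is $1/C$-separated, and $u(x\,\cdot)$ has an $(N,\omega)$-inversion for every $\omega$.
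\item[(b)] $|\lambda|(P^*\cap x\B_t)\le Ct^{Q-1}$ for $t\ge1$.
\item[(c)] The cells of $\D_{k+n_j}$ in $P^*$ have diameter at most $C2^{-n_j}$.
\item[(d)] The ball $x\B_{4R2^j}$ lies in the cell of $\D_{k-n_j}$ containing $x$.
\end{enumerate}
In (a) we used that composing with $\Theta_x$ changes the averages $\langle\cdot\rangle$ on $\B_N$ by $O(r^\gamma)$.

For $0\le j\le J$, let $\lambda_j$ be the measure obtained by concentrating the vector $\lambda(P)$ at one point of $P$, for each cell $P\subset P^*$ of $\D_{k+n_j}$. Define the \emph{excess}
\[
\Ex_j=\big(|\lambda_j|-\omega_j\cdot\lambda_j\big)+\big(|\lambda_j|-\omega_{j+1}\cdot\lambda_j\big),
\]
which is a sum of two nonnegative measures. Summing over the cells $P^*$, and using that $c_p$ is bounded on $K$, we get
\begin{equation}\label{eq_total}
r^{Q-1}\sum_{P^*}\Ex_j(P^*)\le C\big(2T_{k+n_j}-T_{k-n_j}-T_{k-n_{j+1}}\big)\le2C\big(T_{k+n_{j+1}}-T_{k-n_{j+1}}\big).
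\end{equation}
For $x\in\Net$ consider the box $\Bx_j(x)=x\,\sigma^{\omega_j(x)}_{2^j}\B_{4R}$. We say that $x$ \emph{passes test $j$} if
\[
\Ex_j(\Bx_j(x))\le\beta^22^{j(q-9/4)}.
\]

\begin{lem}\label{lem_tests}
For a suitable choice of $\beta$ and $n_0$, and for large $k$, the following holds. If $x\in\Net$ passes tests $0,\dots,j$, then $x$ is both $(2^j,\omega_j(x))$-critical and $(2^j,\omega_{j+1}(x))$-critical for $u$, and $|\lambda_j|(\Bx_j(x))\ge2^{jq}/C$.
\end{lem}
\begin{proof}
Suppose that $x$ passes test $i$, and put $\ell=2^i$. By (d), the functions $\omega_i$ and $\omega_{i+1}$ are constant on $\Bx_i=\Bx_i(x)$, and we use the same symbols for their values there. Let $\Bx_i'=x\,\sigma^{\omega_i}_\ell\B_{3R}$.

Take a unit vector $\omega$ with $|\omega-\omega_i|\le1/\ell$ and $\psi\in C_c^\infty(\B_R)$. Define $\vp$ by $\vp(x\,\sigma^\omega_\ell y)=\psi(y)$. Then $\|\vp\|\le\|\psi\|$, and $\spt\vp\subset\Bx_i'$ by \eqref{eq_boxes}. By (b) and (c),
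\[
\Big|\int\vp\,d(\lambda-\lambda_i)\Big|\le C2^{-n_i}\ell^{Q-1}\|\psi\|.
\]
Recall that $r^\gamma\le2^{-n_i}$. If $n_0$ is large in terms of $\beta$, then Lemma~\ref{lem_chart}(iii) and a change of variables give
\begin{equation}\label{eq_ibp}
\Big|\int u(x\,\sigma^\omega_\ell\,\cdot)\,Y_\xi\psi+\ell_\xi\,\ell^{-q}\int\vp\,\xi\cdot d\lambda_i\Big|\le\beta\ell^{-1}\|\psi\|.
\end{equation}
Here $\ell_\xi=1$ for $\xi=\omega$, and $\ell_\xi=\ell$ for unit $\xi\perp\omega$. When $\omega=\omega_i$, the same argument gives \eqref{eq_ibp} for all $\psi\in C^\infty_c(\B_{4R})$.

Apply \eqref{eq_ibp} with $\xi=\omega=\omega_i$ and a fixed cutoff $0\le\psi\le1$ equal to $1$ on $\B_{3R}$. We obtain
\[
|\lambda_i|(\Bx_i')\le\int\vp\,\omega_i\cdot d\lambda_i+\Ex_i(\Bx_i)\le C\ell^q.
\]
For $z\in\R^m$ and unit $\omega'$ we have $\big|z-|z|\omega'\big|^2=2|z|(|z|-\omega'\cdot z)$. The Cauchy--Schwarz inequality and test $i$ therefore give
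\begin{equation}\label{eq_tilt}
\big|\lambda_i-\omega'|\lambda_i|\big|(\Bx_i')\le C\beta\ell^{q-9/8}\qquad\text{for }\omega'\in\{\omega_i,\omega_{i+1}\}.
\end{equation}
This has two consequences.

First, let $|\omega-\omega_i|\le\beta'\ell^{-9/8}$ with $\beta'\le1$. Then $\big|\lambda_i-\omega|\lambda_i|\big|(\Bx_i')\le C(\beta+\beta')\ell^{q-9/8}$. Inserting this in \eqref{eq_ibp} with $\psi\ge0$ shows that
\begin{equation}\label{eq_almost}
u(x\,\sigma^\omega_\ell\,\cdot)\in\CN^\omega\big(C_1(\beta+\beta')\ell^{-1/8},R\big).
\end{equation}

Second, suppose in addition that $x$ is $(\ell,\omega_i)$-critical. Use in \eqref{eq_ibp} the function $\psi$ from Proposition~\ref{pro_cover}(i). For small $\beta$ this gives $|\lambda_i|(\Bx_i')\ge\ell^q/C$, and then \eqref{eq_tilt} implies
\begin{equation}\label{eq_step}
|\omega_i-\omega_{i+1}|\le C_2\beta\,2^{-9i/8}.
\end{equation}

Choose $\beta$ so small that also $2C_2\beta\le1$ and $C_1(1+2C_2)\beta\le\eta$. We argue by induction on $j$, assuming \eqref{eq_step} for all $i<j$. Summing, we get $|\omega_i-\omega_j|\le2C_2\beta\,2^{-9i/8}$ for $i\le j$. By (a) and \eqref{eq_almost}, the point $x$ is $(2^j,\omega_j)$-critical. The second consequence now gives the lower bound on the mass, as well as \eqref{eq_step} for $i=j$. Summing again, we get $|\omega_i-\omega_{j+1}|\le2C_2\beta\,2^{-9i/8}$ for $i\le j$, so $x$ is also $(2^j,\omega_{j+1})$-critical.
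\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro_packing}]
From now on constants may depend on $\beta$ and $n_0$, but not on the radii $\tau_i$. Fix $j\le J$ and a cell $P\subseteq P^*$ of $\D_{k-n_j}$. Consider the points of $\Net\cap P$ whose first failed test is test $j$. Their boxes $\Bx_j(x)$ lie in $P$ by (d), and they are balls of radius $4R$ for one left-invariant distance. Choose a maximal disjoint family of these boxes. It has at most $\beta^{-2}2^{-j(q-9/4)}\Ex_j(P)$ members, and the doubled boxes cover all the points under consideration.

If $j\ge1$, these points are $(2^{j-1},\omega_P)$-critical by Lemma~\ref{lem_tests}. Each doubled box is covered by $C$ left translates of $\sigma^{\omega_P}_{2^{j-1}}\B_1$. By Proposition~\ref{pro_cover}(ii) and (a), it contains at most $C2^{j(q-5/2)}$ of the points. For $j=0$ this bound follows from (a) alone. Hence at most $C2^{-j/4}\Ex_j(P)$ points of $\Net\cap P$ first fail at test $j$.

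The points that pass all the tests $0,\dots,J$ are $(2^J,\omega_J)$-critical, and we count them in the same way with the boxes $\Bx_J$. Each box now has $|\lambda_J|$-measure at least $2^{Jq}/C$, so there are at most $C2^{-5J/2}|\lambda|(P^*)$ such points in $P^*$.

Summing over all cells and using \eqref{eq_total}, we find
\[
2^{-k(Q-1)}\#\{p\in\Net_k\text{ padded}\}\le C\sum_{j\le J(k)}2^{-j/4}\big(T_{k+n_{j+1}}-T_{k-n_{j+1}}\big)+C2^{-J(k)}\mu(K').
\]
For fixed $j$, the differences $T_{k+n_{j+1}}-T_{k-n_{j+1}}$ telescope in $k$, and their sum is at most $2n_{j+1}\mu(K')$. The sum over $k$ of the right-hand side is therefore at most
\[
C\mu(K')\Big(\sum_j2^{-j/4}n_{j+1}+\sum_k2^{-J(k)}\Big)<\infty.
\]
This bound does not depend on the radii $\tau_i$, and neither do the sets $\Net_k$. Taking expectations and using \eqref{eq_padded} concludes the proof.
\end{proof}

\subsection{Blow-ups and hypersurfaces}

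\begin{teo}\label{teo_blowup}
Let $X$ be free and let $E$ have locally finite $X$-perimeter. For $|D_X\chi_E|$-almost every $p$, the functions $\chi_E\circ\Phi_p\circ\delta_r$ converge in $L^1_\loc(\G)$, as $r\to0$, to the characteristic function of $\{\nu_E(p)\cdot\pi>0\}$.
\end{teo}
\begin{proof}
Fix $K,K'$ as above. The set $\mathcal A_k^N$ is covered by the balls $B(p,2^{1-k})$ with $p\in\Net_k$, and each of these has $\mu$-measure at most $CN2^{-k(Q-1)}$. By Proposition~\ref{pro_packing} and the Borel--Cantelli lemma, $\mu$-almost every $p\in K$ lies in only finitely many of the sets $\mathcal A_k^N$, for each $N\in\N$. Fix such a point $p$ at which Theorem~\ref{teo_agm} also applies. Let $\chi_F$ be the limit of the rescalings along a sequence $r_i\to0$ in $2^{-\N}$.

Suppose that $F$ is not, up to a null set, of the form $\{\omega\cdot\pi>0\}$. Since $F$ and its complement have positive measure in every $\B_R$, neither is it of the form $\{\omega\cdot\pi>c\}$ with $c\in[-\infty,\infty]$. So for every unit $\omega$ there are a density point $a$ of $F$ and a density point $b$ of $\G\setminus F$ with $\omega\cdot(\pi(b)-\pi(a))>0$. By compactness of the sphere, finitely many pairs $(a,b)$ serve for all $\omega$, with a uniform positive lower bound for this quantity.

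For a small $\tau\in2^{-\N}$ and a large $N$, the points $\delta_{1/\tau}a$ and $\delta_{1/\tau}b$ then give a strong $(N,\omega)$-inversion of $\chi_F\circ\delta_\tau$ for every $\omega$, with strict inequalities. The same is true of $\chi_E\circ\Phi_p\circ\delta_{\tau r_i}$ for large $i$. After increasing $N$ to account for the density bound at $p$, we find that $p\in\mathcal A_k^N$ for infinitely many $k$. This is a contradiction.

Thus $F=\{\omega\cdot\pi>0\}$ for some $\omega$, and $\omega=\nu_E(p)$ because $\chi_F\in\CN^{\nu_E(p)}$. By compactness, the rescalings converge to this half-space along $r\in2^{-\N}$. Since the half-space is invariant under dilations, they converge as $r\to0$.
\end{proof}

For equiregular spaces, the next result is essentially contained in \cite{dm}. We give a proof that needs only the doubling property.

\begin{pro}\label{pro_whitney}
Let $(\R^n,X)$ be any CC space, let $u\in L^1_\loc(\Omega)$, and let $\mu$ be a Radon measure on $\Omega$. Then $\mu$-almost all of $\J_u$ is covered by countably many compact subsets of $\J_u$, each contained in a $C^1_X$-hypersurface.
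\end{pro}
\begin{proof}
For $p\in\J_u$ let $\zeta(p)\in\R^n$ be the vector of least norm such that $f_p(y)=\zeta(p)\cdot(y-p)$ satisfies $Xf_p(p)=\nu_u(p)$. It is a Borel function of $p$. By the theorems of Lusin and Egorov, it suffices to treat a compact set $K\subseteq\J_u$ on which $u^\pm$ and $\zeta$ are continuous and \eqref{eq_jump} holds uniformly with $f=f_p$. Note that $Xf_p(y)$ is continuous in $(p,y)$. In particular, $f_p$ is $2$-Lipschitz for $d$ on a ball of uniform radius about $p$.

We claim that
\begin{equation}\label{eq_whitney}
f_p(p')=o(d(p,p'))\qquad\text{uniformly for }p,p'\in K.
\end{equation}
Otherwise, for some $\tau\in(0,1)$ there are pairs $p,p'$ with $r=d(p,p')\to0$ and $|f_p(p')|\ge\tau r$. Then $f_p$ has constant sign on $B(p',\tau r/4)$. By \eqref{eq_jump} at $p$ and doubling, the mean oscillation of $u$ on this ball tends to $0$. On the other hand, the ball contains the two balls of radius $\tau r/64$ centred at $\exp(\pm\frac{\tau r}8X_{\nu_u(p')})(p')$, on which $f_{p'}$ has opposite signs. By \eqref{eq_jump} at $p'$, the mean oscillation stays above a positive multiple of $\min_K|u^+-u^-|$. This contradiction proves \eqref{eq_whitney}.

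Let $\varrho=d(\cdot,K)$ and let $U$ be a small neighbourhood of $K$. Using doubling and the smooth bump functions of \cite{ns}, take a Whitney partition of unity $(\phi_i)$ on $U\setminus K$ with bounded overlap and
\[
\spt\phi_i\subset B(y_i,\varrho(y_i)/2),\qquad|X\phi_i|\le C/\varrho(y_i).
\]
Let $p_i\in K$ be nearest to $y_i$. Define $f=\sum\phi_if_{p_i}$ on $U\setminus K$ and $f=0$ on $K$. Then $|f|\le C\varrho$.

Let $y\in\spt\phi_i$ and let $p\in K$ be nearest to $y$. Then $d(p,p_i)\le C\varrho(y)$, and by \eqref{eq_whitney}
\[
|f_{p_i}(y)-f_p(y)|\le|f_{p_i}(p)|+2\varrho(y)\sup_{B(p,2\varrho(y))}|Xf_{p_i}-Xf_p|=o(\varrho(y)).
\]
Hence, as $\varrho(y)\to0$,
\[
Xf(y)=\sum\phi_i(y)Xf_{p_i}(y)+\sum\big(f_{p_i}(y)-f_p(y)\big)X\phi_i(y)=\nu_u(p)+o(1).
\]
So $Xf$ extends continuously to $K$ with the value $\nu_u$.

To see that this extension is the distributional gradient on $U$, use the cutoffs $\chi_t=\sum_{\varrho(y_i)>t}\phi_i$. The function $fX\chi_t$ is uniformly bounded and supported in $\{\varrho\le Ct\}$. It tends to $0$ in $L^1$ as $t\to0$, because $\leb^n(K)=0$. Thus $f$ is of class $C^1_X$, and $\{f=0,\ Xf\ne0\}$ is a $C^1_X$-hypersurface containing $K$.
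\end{proof}

\subsection{Proof of Theorem~\ref{teo_structure}}

\begin{proof}
(i) The statement is local, so we may use the lifting of Theorem~\ref{teo_rs}(i). By Theorem~\ref{teo_blowup}, $|D_{\tilde X}\chi_{E\times V}|$-almost every point $\tilde p=(p,t)$ is a jump point of $\chi_{E\times V}$ with triple $(1,0,\nu_E(p))$: in \eqref{eq_jump} take $f=\nu_E(p)\cdot(\pi\circ\Phi_{\tilde p}^{-1})$. Lemma~\ref{lem_lift} and Fubini's theorem give the first assertion. The second follows from Proposition~\ref{pro_whitney} with $\mu=|D_X\chi_E|$.

(iii) Property $\mathcal R$ follows from (i) and Theorem~\ref{teo_known}(iv). The remaining statements then follow from Theorem~\ref{teo_known}(ii),(iii).

(ii) Suppose first that the space is equiregular. Theorem~\ref{teo_known}(ii) gives $|D_Xu|(\Su_v\setminus\Su_u)=0$. Together with (iii), it also gives $|D_Xu|(\Su_u\setminus\J_u)=0$. Hence $|D_Xu|(\Su_v\setminus\J_u)=0$. In a general CC space, apply this to the lifted functions $\tilde u,\tilde v$ and use Lemma~\ref{lem_lift}. The last assertion follows by taking $v=u$ and applying Proposition~\ref{pro_whitney} with $\mu=|D_Xu|$.
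\end{proof}

\section{Proof of Theorem~\ref{teo_approx}}\label{sec_approx}

Fix $u\in\bv_X(\Omega)$. By Theorem~\ref{teo_structure}(ii),
\[
D^c_Xu:=D^s_Xu\res(\Omega\setminus\J_u)=D^s_Xu\res(\Omega\setminus\Su_u).
\]

\subsection{Construction of the approximating functions}

\begin{construction}\label{con_approx}
Let $\ve>0$. By Proposition~\ref{pro_whitney} and inner regularity, there are finitely many disjoint compact subsets of $\J_u$, each contained in a $C^1_X$-hypersurface, whose union $K$ satisfies $|D_Xu|(\J_u\setminus K)<\ve$. Intersect these hypersurfaces with pairwise disjoint neighbourhoods of the compact sets in $\Omega$. Their union is then a single $C^1_X$-hypersurface containing $K$.

Let $\Omega'=\Omega\setminus K$ and let $\varrho$ be the Euclidean distance from $K$, with $\varrho=\infty$ if $K=\emptyset$. Take a locally finite partition of unity $(\zeta_i)_{i\ge1}\subset C_c^\infty(\Omega')$. Write $D_Xu=g\leb^n+D^s_Xu$. Then
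\[
D_X(\zeta_iu)=g_i\leb^n+\zeta_iD^s_Xu,\qquad g_i=\zeta_ig+uX\zeta_i,\qquad\sum_ig_i=g\ \text{ on }\Omega'.
\]
For a standard Euclidean mollifier $\phi_i$, put $v_i=\phi_i*(\zeta_iu)$. We choose the radius of $\phi_i$ so small that the supports of the $v_i$ form a locally finite family of compact subsets of $\Omega'$, and
\begin{equation}\label{eq_moll}
\int|v_i-\zeta_iu|\,e^{1/\varrho}<2^{-i}\ve,\qquad\big\|Xv_i-g_i-\phi_i*(\zeta_iD^s_Xu)\big\|_{L^1}<2^{-i}\ve.
\end{equation}
The second condition can be met by Friedrichs' lemma \cite{fr,fssc96}, which states that $X(\phi*w)-\phi*D_Xw\to0$ in $L^1$ as the radius of $\phi$ tends to $0$, for every compactly supported $w\in\bv_X$. Finally, set $u_\ve=\sum_iv_i\in C^\infty(\Omega')$.
\end{construction}

\subsection{Estimates on the total variation}

\begin{pro}\label{pro_est}
The function $u_\ve$ is piecewise smooth with $\J_{u_\ve}=K$, and
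\[
\|u-u_\ve\|_{L^1(\Omega)}<\ve,\qquad|D_X(u-u_\ve)|(\Omega)\le2|D^c_Xu|(\Omega)+3\ve.
\]
\end{pro}
\begin{proof}
Let $w=u-u_\ve$. Summing \eqref{eq_moll}, and recalling that $\leb^n(K)=0$, we get
\begin{equation}\label{eq_w}
\int_\Omega|w|\,e^{1/\varrho}<\ve,\qquad|D_Xw|(\Omega')\le2|D^s_Xu|(\Omega')+\ve\le2|D^c_Xu|(\Omega)+3\ve.
\end{equation}
Let $\chi_t=\min\{1,(\varrho/t-1)^+\}$, which is Lipschitz and vanishes near $K$. The first estimate in \eqref{eq_w} gives
\[
\int|w||X\chi_t|\le Ct^{-1}e^{-1/(2t)}\ve\to0\qquad\text{as }t\to0.
\]
So $\chi_tw\to w$ in $L^1(\Omega)$, while $D_X(\chi_tw)=\chi_tD_Xw+wX\chi_t\,\leb^n$ converges in total variation to $D_Xw\res\Omega'$. Hence $w\in\bv_X(\Omega)$ and $|D_Xw|(K)=0$. This proves the two estimates.

For $p\in K$ and small $r$ we have $\varrho\le Cr$ on $B(p,r)$, and $\leb^n(B(p,r))\ge r^{ns}/C$. Therefore
\[
\fint_{B(p,r)}|w|\le Cr^{-ns}e^{-1/(Cr)}\ve\to0.
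\]
Thus $u_\ve$ has the same jump as $u$ at every point of $K$. Since $u_\ve$ is smooth elsewhere, $\J_{u_\ve}=K$.
\end{proof}

\subsection{Proof of Theorem~\ref{teo_approx}}

\begin{proof}
We start with the lower bound. Let $v_k\in\sbv_X(\Omega)$ converge to $u$ in $L^1(\Omega)$, and write $D_X(u-v_k)=D^c_Xu+\mu_k$. The measure $\mu_k$ is the sum of an absolutely continuous measure and a measure concentrated on $\J_u\cup\Su_{v_k}$. By Theorem~\ref{teo_structure}(ii), this set is $|D^c_Xu|$-negligible. So $\mu_k$ and $D^c_Xu$ are mutually singular, and
\[
|D_X(u-v_k)|(\Omega)=|D^c_Xu|(\Omega)+|\mu_k|(\Omega).
\]
Since $u-v_k\to0$ in $L^1(\Omega)$, we have $\mu_k\to-D^c_Xu$ in the sense of distributions. Lower semicontinuity gives $\liminf_k|\mu_k|(\Omega)\ge|D^c_Xu|(\Omega)$, which proves the lower bound.

Now let $u_k$ be the function given by Construction~\ref{con_approx} with $\ve=1/k$. Piecewise smooth functions belong to $\sbv_X(\Omega)$, so Proposition~\ref{pro_est} and the lower bound show that $|D_X(u-u_k)|(\Omega)\to2|D^c_Xu|(\Omega)$. Consequently, $u$ is a limit of piecewise smooth functions in the $\bv_X$ norm if and only if $D^c_Xu=0$, that is, if and only if $u\in\sbv_X(\Omega)$.
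\end{proof}

\begin{thebibliography}{99}

\bibitem{as}
{\sc Agrachev, A.~A., and Sachkov, Y.~L.}
{\em Control theory from the geometric viewpoint}. Springer, Berlin, 2004.

\bibitem{amb01}
{\sc Ambrosio, L.}
Some fine properties of sets of finite perimeter in Ahlfors regular metric measure spaces.
{\em Adv. Math. 159} (2001), 51--67.

\bibitem{amb02}
{\sc Ambrosio, L.}
Fine properties of sets of finite perimeter in doubling metric measure spaces.
{\em Set-Valued Anal. 10} (2002), 111--128.

\bibitem{agm}
{\sc Ambrosio, L., Ghezzi, R., and Magnani, V.}
BV functions and sets of finite perimeter in sub-Riemannian manifolds.
{\em Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 32} (2015), 489--517.

\bibitem{akl}
{\sc Ambrosio, L., Kleiner, B., and Le~Donne, E.}
Rectifiability of sets of finite perimeter in Carnot groups: existence of a tangent hyperplane.
{\em J. Geom. Anal. 19} (2009), 509--540.

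\bibitem{amp}
{\sc Ambrosio, L., Miranda, Jr., M., and Pallara, D.}
Special functions of bounded variation in doubling metric measure spaces.
{\em Quad. Mat. 14} (2004), 1--45.

\bibitem{bld}
{\sc Bellettini, C., and Le~Donne, E.}
Sets with constant normal in Carnot groups: properties and examples.
{\em Comment. Math. Helv. 96} (2021), 149--198.

\bibitem{ckn}
{\sc Cheeger, J., Kleiner, B., and Naor, A.}
Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$.
{\em Acta Math. 207} (2011), 291--373.

\bibitem{dg}
{\sc De~Giorgi, E.}
Nuovi teoremi relativi alle misure $(r-1)$-dimensionali in uno spazio ad $r$ dimensioni.
{\em Ricerche Mat. 4} (1955), 95--113.

\bibitem{dpfp}
{\sc De~Philippis, G., Fusco, N., and Pratelli, A.}
On the approximation of SBV functions.
{\em Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. 28} (2017), 369--413.

\bibitem{delnin}
{\sc Del~Nin, G.}
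Rectifiability of the jump set of locally integrable functions.
arXiv:2001.04675.

\bibitem{dm}
{\sc Di~Marco, M.}
Whitney extension theorem and intrinsic rectifiability of jump sets in Carnot-Carath\'eodory spaces.
arXiv:2609.10471.

\bibitem{ddv}
{\sc Di~Marco, M., Don, S., and Vittone, D.}
SBV functions in Carnot-Carath\'eodory spaces.
arXiv:2503.04285.

\bibitem{dlmv}
{\sc Don, S., Le~Donne, E., Moisala, T., and Vittone, D.}
A rectifiability result for finite-perimeter sets in Carnot groups.
arXiv:1912.00493.

\bibitem{dv}
{\sc Don, S., and Vittone, D.}
Fine properties of functions with bounded variation in Carnot-Carath\'eodory spaces.
{\em J. Math. Anal. Appl. 479} (2019), 482--530.

\bibitem{fed}
{\sc Federer, H.}
{\em Geometric measure theory}. Springer, New York, 1969.

\bibitem{fed70}
{\sc Federer, H.}
The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension.
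{\em Bull. Amer. Math. Soc. 76} (1970), 767--771.

\bibitem{fssc96}
{\sc Franchi, B., Serapioni, R., and Serra~Cassano, F.}
Meyers-Serrin type theorems and relaxation of variational integrals depending on vector fields.
{\em Houston J. Math. 22} (1996), 859--890.

\bibitem{fssc01}
{\sc Franchi, B., Serapioni, R., and Serra~Cassano, F.}
Rectifiability and perimeter in the Heisenberg group.
{\em Math. Ann. 321} (2001), 479--531.

\bibitem{fssc03}
{\sc Franchi, B., Serapioni, R., and Serra~Cassano, F.}
On the structure of finite perimeter sets in step 2 Carnot groups.
{\em J. Geom. Anal. 13} (2003), 421--466.

\bibitem{fr}
{\sc Friedrichs, K.~O.}
The identity of weak and strong extensions of differential operators.
{\em Trans. Amer. Math. Soc. 55} (1944), 132--151.

\bibitem{ldm}
{\sc Le~Donne, E., and Moisala, T.}
Semigenerated Carnot algebras and applications to sub-Riemannian perimeter.
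{\em Math. Z. 299} (2021), 2257--2285.

\bibitem{marchi}
{\sc Marchi, M.}
Regularity of sets with constant intrinsic normal in a class of Carnot groups.
{\em Ann. Inst. Fourier (Grenoble) 64} (2014), 429--455.

\bibitem{ns}
{\sc Nagel, A., and Stein, E.~M.}
Differentiable control metrics and scaled bump functions.
{\em J. Differential Geom. 57} (2001), 465--492.

\bibitem{nsw}
{\sc Nagel, A., Stein, E.~M., and Wainger, S.}
Balls and metrics defined by vector fields. I. Basic properties.
{\em Acta Math. 155} (1985), 103--147.

\bibitem{ny}
{\sc Naor, A., and Young, R.}
Foliated corona decompositions.
{\em Acta Math. 229} (2022), 55--200.

\bibitem{ntv}
{\sc Nazarov, F., Treil, S., and Volberg, A.}
The $Tb$-theorem on non-homogeneous spaces.
{\em Acta Math. 190} (2003), 151--239.

\bibitem{rs}
{\sc Rothschild, L.~P., and Stein, E.~M.}
Hypoelliptic differential operators and nilpotent groups.
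{\em Acta Math. 137} (1976), 247--320.

\bibitem{sc}
{\sc S\'anchez-Calle, A.}
Fundamental solutions and geometry of the sum of squares of vector fields.
{\em Invent. Math. 78} (1984), 143--160.

\end{thebibliography}
\end{document}
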